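# Coarse homology and the classification of quantum walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify quantum walks on $\mathbb Z^d$, that is, unitaries of finite propagation, up to ancillas and circuits of finite depth. The group of classes is $\mathbb Z$ for $d=1$, cyclic of order $2^{d/2-2}$ for even $d\ge 6$, and trivial otherwise. Thus every walk is stably a product of shifts and coins if $d\le5$ or $d$ is odd, and this fails in all other dimensions.

We also classify projections of finite propagation and treat the periodic versions of both problems. The groups arise as cokernels of a comparison between two coarse homology theories.

**Contents.** 1 Introduction. *Part I:* 2 Controlled Hilbert spaces, 3 Coarse homology theories. *Part II:* 4 Positive forms, 5 Cuts. *Part III:* 6 The classification of walks, 7 The periodic case.

## 1 Introduction

A quantum walk on $\mathbb Z^d$ is a unitary of finite propagation on a sum $\bigoplus_{x\in\mathbb Z^d}H_x$ of finite-dimensional Hilbert spaces. There are two obvious kinds. A *coin* is block diagonal with blocks of bounded diameter, and a *shift* translates a part of each space $H_x$. The factorization problem asks whether every walk is a product of coins and shifts. One may first add *ancillas*, i.e., summands on which the walk is the identity.

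For $d=1$ the answer is yes, and the only invariant modulo coins is an integer flow [Ki, GNVW, CGW]. The cutting argument of Freedman–Hastings [FH] for cellular automata also gives a positive answer for $d=2$. For $d\ge3$ there was, to our knowledge, neither a factorization theorem nor a counterexample. Topological $K$-theory does not decide the question, since its higher-dimensional invariants vanish when the propagation is strictly finite [Re].

Let $QW(\mathbb Z^d)$ denote the group of walks modulo ancillas and products of coins. Our main result, Theorem 6.3, is

$$
QW(\mathbb Z^d)\cong
\begin{cases}
\mathbb Z & d=1,\\
\mathbb Z/2^{d/2-2} & d\ge6\text{ even},\\
0&\text{otherwise.}
\end{cases}
$$

All classes have translation-invariant representatives. In particular, some unitary matrix of Laurent polynomials in six variables is not a product of shifts and coins, whatever ancillas are allowed.

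A related question is whether the range of a projection of finite propagation has an orthonormal basis of vectors with uniformly bounded supports (compactly supported Wannier functions). Sathe–Harper–Roy [SHR] proved this on $\mathbb Z$ and obtained partial results on $\mathbb Z^n$. Theorem 5.7 shows that the stable answer is yes if $n\le4$ or $n$ is even, and no for all odd $n\ge5$.

The method comes from Bunke–Engel–Kasprowski–Winges [BEKW]. A localizing invariant applied to a category of controlled objects is a coarse homology theory, so it can be computed from excision and flasqueness. In Section 2 we introduce controlled Hilbert spaces. In Section 3 we compute their algebraic $K$-theory, $L$-theory and topological $K$-theory in this way.

None of these three theories classifies projections, because $L$-theory permits stabilization by negative definite forms. Sections 4 and 5 contain the new step, a surgery which cancels negative directions against positive ancillas. It identifies the group of projections with the cokernel of a map from $L$-theory to topological $K$-theory. The power of two comes from the ratio between the indices of the signature operator and the Dirac operator.

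In Section 6 we pass from projections to walks by the dimension shift of Pedersen [P]. In Section 7 we use the equivariant categories to show that periodic walks with trivial class factor periodically.

The use of $L$-theory for a problem of this type is due to Haah [H] and Yang [Y], who classify Clifford automata. Homology theories for general quantum cellular automata were constructed by Ji–Yang [JY] and Ludewig [Lud]. All our positive results are stable, and we do not decide when the ancillas can be removed. We make no claim about interacting automata.

# Part I. Controlled objects

## 2 Controlled Hilbert spaces

### 2.1 Basic notions

We give $\mathbb Z^n$ the maximum metric. Let $X$ be a subset of $\mathbb Z^n$.

**Definition 2.1.** A *bundle* on $X$ is a family $(H_x)_{x\in X}$ of finite-dimensional complex Hilbert spaces, which we identify with its Hilbert sum $H$. A linear map between bundles has *propagation at most $r$* if its matrix entry at $(x,y)$ vanishes whenever $|x-y|>r$.

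We write $\mathbf A(X)$ for the category of bundles and bounded linear maps of finite propagation. Taking norm closures of the morphism spaces gives the $C^*$-category $\bar{\mathbf A}(X)$.

Thus $\mathbf A(X)$ is the category of controlled objects of [BEKW, Sec. 8.2], restricted to bounded morphisms. The dimensions of the spaces $H_x$ need not be bounded. Unless stated otherwise, *operator* means a morphism of $\mathbf A$, and *projection* means a self-adjoint idempotent in $\mathbf A$. Two projections in $\bar{\mathbf A}$ are *equivalent* if they are Murray–von Neumann equivalent there.

For a subgroup $\Lambda$ of $\mathbb Z^n$ we have the categories $\mathbf A^\Lambda$ and $\bar{\mathbf A}^\Lambda$ of equivariant bundles and invariant operators. If $\Lambda$ has finite index, then $\mathbf A^\Lambda(\mathbb Z^n)$ is equivalent to the category of finitely generated free $\mathbb C[\Lambda]$-modules. In this case $K_0(\bar{\mathbf A}^\Lambda(\mathbb Z^n))\cong K^0(\hat\Lambda)$, where $\hat\Lambda$ is the dual torus.

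Let $\tau$ be the unit translation in the last coordinate $x_n$, and let $\chi_t$ be the projection onto $\{x_n\ge t\}$. A *slab* is a set on which $x_n$ is bounded. By *collapsing* this coordinate we regard bundles and operators on a slab as living on $\mathbb Z^{n-1}$. We write $\bar{\mathbf I}$ for the closure of the ideal of operators supported in some slab.

Let $T$ be an endomorphism of a bundle supported in $\{x_n\ge t\}$. Then $T^\infty:=\bigoplus_{j\ge0}\tau^jT\tau^{-j}$ again acts on a bundle, and

$$T\oplus T^\infty\cong T^\infty \tag{2.1}$$

by a unitary of propagation one. The same holds for the other half-space.

### 2.2 Forms

**Definition 2.2.** A *form* is a self-adjoint operator $B$ for which there is an operator $B^\dagger$ with $BB^\dagger B=B$. An *isometry* from $B$ to $B'$ is an operator $u$ such that $u^*B'u=B$ and $B'uv=B'$ for some operator $v$.

We may take $B^\dagger$ to be self-adjoint. The operator $v$ is an isometry from $B'$ to $B$, and $u^*B'=Bv$. If $B$ and $B'$ are projections, then $w:=B'uB$ satisfies $w^*w=B$ and $ww^*=B'$.

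A form on $H$ is the same as a non-degenerate Hermitian form on the *underlying object* $(H,B^\dagger B)$ in the idempotent completion of $\mathbf A$. We let $W(X)$ denote the Witt group of these forms. Recall that $B\oplus-B$ is the hyperbolic form on the underlying object of $B$. The hyperbolic form on a bundle $F$ is $1_F\oplus-1_F$. Hence every form is a direct summand of some $1_F\oplus-1_F$.

A form $B$ has closed range. So its spectral projection $q(B)$ for the interval $(-\infty,0)$ belongs to $\bar{\mathbf A}$.

Let $u$ be an isometry from $B$ to $B'$, and put $q:=q(B)$ and $q':=q(B')$.

**Lemma 2.3.** *The map $q'uq\colon\operatorname{im}q\to\operatorname{im}q'$ is invertible. In particular, $q$ and $q'$ are equivalent.*

*Proof.* There is $\epsilon>0$ such that for all $\xi$ in $\operatorname{im}q$ we have
$$-\epsilon|\xi|^2\ge\langle B\xi,\xi\rangle=\langle B'u\xi,u\xi\rangle\ge-\|B'\|\,|q'u\xi|^2 .$$
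Hence $q'uq$ is bounded below, and likewise $qvq'$ is bounded below. The identity $(q'uq)^*B'q'=Bq\,(qvq')$ shows that $(q'uq)^*$ is bounded below as well. Polar decomposition gives the equivalence. ∎

We therefore have invariants
$$\nu(B):=[q(B)],\qquad \operatorname{sig}(B):=\nu(-B)-\nu(B)$$
in $K_0(\bar{\mathbf A}(X))$. The sum $\nu(B)+\nu(-B)$ is the class of the underlying object, and $\operatorname{sig}$ is a homomorphism on $W(X)$.

Let $B$ be a form on $H$, and let $y\colon F\to H$ satisfy $y^*By=\kappa1_F$ with $\kappa=\pm1$. We define the *reduction*
$$B_y:=B-\kappa\,Byy^*B .$$

**Lemma 2.4.**

1. *$B_y$ is a form, and $B\cong B_y\oplus\kappa1_F$.*
2. *Assume that $\kappa=-1$. Then $q(B)y$ has closed range, and $q(B_y)$ is equivalent to the projection onto the orthogonal complement of this range in $\operatorname{im}q(B)$.*

*Proof.* The operator $e:=1-\kappa yy^*B$ is idempotent, $ey=0$, and $B_y=Be=e^*B$. Hence $B_yB^\dagger B_y=B_y$. The row $(e,y)$ is an isometry from $B_y\oplus\kappa1_F$ to $B$, since $e+y(\kappa y^*B)=1$.

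For $\kappa=-1$, Lemma 2.3 says that
$$\big(q(B)e,\ q(B)y\big)\colon\operatorname{im}q(B_y)\oplus F\to\operatorname{im}q(B)$$
is invertible. This gives the second assertion. ∎

## 3 Coarse homology theories

### 3.1 Excision and flasqueness

Let $E(X)$ denote one of the three spectra
$$K(\mathbf A(X)),\qquad \mathbb L^{\langle-\infty\rangle}(\mathbf A(X)),\qquad K^{\rm top}(\bar{\mathbf A}(X)),$$
where $K$ is non-connective algebraic $K$-theory. Let $m\ge1$.

**Proposition 3.1.** *The Mayer–Vietoris boundary map is an isomorphism $E_j(\mathbb Z^m)\to E_{j-1}(\mathbb Z^{m-1})$.*

*Proof.* The algebra of $\bar{\mathbf A}(X)$ has the $K$-theory of the Roe algebra of $X$, so the third case is [HRY].

For the other two we follow [BEKW, Sec. 8.3]. Consider the complementary pair consisting of $Z:=\{x_m\ge0\}$ and the big family $\mathcal Y:=(\{x_m\le t\})_t$. The bundles supported on a member of $\mathcal Y$ define Karoubi filtrations of $\mathbf A(Z)$ and of $\mathbf A(\mathbb Z^m)$. They are given by the decompositions $H=(1-\chi_t)H\oplus\chi_tH$, which are orthogonal and hence compatible with norms and adjoints. The two quotient categories are equivalent by $H\mapsto\chi_0H$.

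Both theories send Karoubi filtrations to fibre sequences [CaP], [CP, Thm. 4.2]. They vanish on $\mathbf A(Z)$ and $\mathbf A(\mathcal Y)$ by (2.1). Finally, collapsing identifies $\mathbf A(Z\cap\mathcal Y)$ with $\mathbf A(\mathbb Z^{m-1})$. ∎

### 3.2 Calculations

We first recall the equivariant case. Let $\Lambda=\ell\mathbb Z^m$, and let $I$ run through the subsets of $[m]:=\{1,\dots,m\}$ of even cardinality.

Let $\beta_I$ be the product of the generators of $K^1(S^1)$ for the circle factors of $\hat\Lambda$ indexed by $I$. These classes form a basis of $K^0(\hat\Lambda)$.

Let $\sigma_I$ in $W(\mathbb C[\Lambda])$ be the symmetric signature of the subtorus of $\mathbb R^m/\Lambda$ with directions $I$. Here we move this class to degree zero by the $2$-periodicity of $L$-theory over $\mathbb C$.

**Theorem 3.2.**

1. *([BHS]) Finitely generated projective $\mathbb C[\Lambda]$-modules are stably free.*
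2. *([R1]) The classes $\sigma_I$ form a basis of $W(\mathbb C[\Lambda])$.*
3. *([Lu], together with [KM] or [HR]) We have $\operatorname{sig}(\sigma_I)=\pm2^{|I|/2}\beta_I$.*

The second assertion is the splitting theorem for Laurent extensions, with $L_j(\mathbb C)=\mathbb Z$ for even $j$ and $L_j(\mathbb C)=0$ for odd $j$.

For the third, [KM] and [HR] identify the algebraic signature with the index of the signature operator twisted by the family of flat line bundles. Lusztig computes this index. On a flat torus of dimension $2k$ the signature operator is the sum of $2^k$ copies of the Dirac operator, whose family index is the top class up to sign.

We now forget the group action. Let $m\ge1$.

**Proposition 3.3.**

1. *The idempotent completion of $\mathbf A(\mathbb Z^m)$ has trivial $K_0$.*
2. *If $m$ is odd, then $W(\mathbb Z^m)$ and $K_0(\bar{\mathbf A}(\mathbb Z^m))$ vanish.*
3. *If $m$ is even, these groups are infinite cyclic with generators $\sigma_{[m]}$ and $\beta_{[m]}$. The other classes $\beta_I$ map to zero.*

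*Proof.* By Proposition 3.1 we have $K_j(\mathbf A(\mathbb Z^m))\cong K_{j-m}(\mathbb C)$, which vanishes for $j\le0$. This proves the first assertion. It also shows that the Rothenberg sequences identify $W(\mathbb Z^m)$ with $L_0^{\langle-\infty\rangle}(\mathbf A(\mathbb Z^m))\cong L_{-m}(\mathbb C)$. Similarly, $K_0(\bar{\mathbf A}(\mathbb Z^m))\cong K^{\rm top}_{-m}(\mathbb C)$. It remains to identify the generators.

On invariant operators the boundary map in topological $K$-theory is the Toeplitz index. So its $m$-fold iterate sends $\beta_{[m]}$ to $\pm1$. If a direction is missing from $I$, then $\beta_I$ is a sum of two classes supported on half-spaces in that direction, and it vanishes by (2.1).

The class $\sigma_{[m]}$ is represented by the chain complex of $\mathbb R^m$ with its Poincaré duality. A half-space is a Poincaré pair with boundary $\mathbb R^{m-1}$. The boundary map in $L$-theory therefore sends the class of $\mathbb R^m$ to that of $\mathbb R^{m-1}$, up to sign; see [R2]. After $m$ steps we reach the class of a point, which generates $L_0(\mathbb C)$. ∎

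**Definition 3.4.** For $m\ge0$ we let $G_m$ be the quotient of $K_0(\bar{\mathbf A}(\mathbb Z^m))$ by the subgroup generated by the classes $\nu(B)$ of all forms $B$. We define $G_m^\Lambda$ in the same way from the equivariant categories.

Since $\nu(-1_F)=[F]$, the classes of bundles vanish in these groups.

**Corollary 3.5.**

1. *If $m=2k\ge2$, then $G_m\cong\mathbb Z/2^{k-1}$, generated by $\beta_{[m]}$. Otherwise $G_m=0$.*
2. *For $\Lambda=\ell\mathbb Z^m$, the classes $\beta_\emptyset$ and $2^{|I|/2-1}\beta_I$ with $I\ne\emptyset$ vanish in $G_m^\Lambda$.*
3. *Let $p$ be a projection on $\mathbb Z^m$ with $m\ge1$. Then there are bundles $M,M',N,N'$ with*
$$p\oplus1_{M'}\oplus-1_{N'}\cong1_M\oplus-1_N. \tag{3.1}$$
*If $p$ is $\ell\mathbb Z^m$-invariant, then the bundles and the isometry can be chosen equivariant.*

*Proof.* For $m=0$ we have $\nu(-1_{\mathbb C})=1$, so $G_0=0$. For $m\ge1$ the underlying object of a form has class zero, so $\operatorname{sig}=-2\nu$. In the equivariant case we have $\operatorname{sig}=\operatorname{rank}-2\nu$. The first two assertions now follow from Theorem 3.2 and Proposition 3.3.

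These results also show that $\operatorname{sig}$ is injective on the Witt group in both cases. The signature of $p$ is the class of its underlying object. Hence $p$ is Witt equivalent to $1_F$ for a bundle $F$. All objects of the idempotent completion are stably isomorphic to bundles. We can therefore take the hyperbolic summands in a Witt equivalence to be defined on bundles, and we obtain (3.1). ∎

# Part II. Projections of finite propagation

## 4 Positive forms

In this section we show that non-negative forms and projections have the same isometry classes, and we give a criterion for a projection to be stably trivial. All constructions preserve invariance under a group of translations.

### 4.1 Sums of squares

The following is Dritschel's argument [D] for trigonometric polynomials. Let $Q$ be a self-adjoint operator on $H$ with $Q\ge\epsilon$ for some $\epsilon>0$.

**Lemma 4.1.** *There is an operator $s\colon H\to H'$ with $Q=s^*s$. The bundle $H'$ is supported within bounded distance of the support of $H$.*

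*Proof.* Write $Q=\sum_vQ_v$, where $Q_v$ consists of the matrix entries at the pairs $(x+v,x)$. This sum is finite, and $\|Q_v\|\le\|Q\|$. For a large integer $\ell$ put
$$\kappa(v):=\prod_i(1-|v_i|/\ell),\qquad \tilde Q:=\sum_v\kappa(v)^{-1}Q_v .$$
The operator $\tilde Q$ converges to $Q$ as $\ell\to\infty$, so we can assume that it is non-negative.

Let $C$ run through all translates of the cube $\{0,\dots,\ell-1\}^n$, and let $\chi_C$ be the corresponding projections. Exactly $\ell^n\kappa(v)$ cubes contain both $x$ and $x+v$. Hence
$$Q=\ell^{-n}\sum_C\chi_C\tilde Q\chi_C .$$
We take $H':=\bigoplus_C\chi_CH$, placing each summand at the lowest corner of its cube, and $s:=\big(\ell^{-n/2}(\chi_C\tilde Q\chi_C)^{1/2}\big)_C$. ∎

Let $B$ be a non-negative form.

**Lemma 4.2.** *$B$ is isometric to a projection, on a bundle supported within bounded distance of that of $B$.*

*Proof.* Put $e:=B^\dagger B$ and $Q:=B+(1-e)^*(1-e)$. The estimate
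$$|\xi|\le\|B^\dagger\|\,\|B\|^{1/2}\langle B\xi,\xi\rangle^{1/2}+|(1-e)\xi|$$
shows that Lemma 4.1 applies, so $Q=t^*t$ for an operator $t$. Then $s:=te$ satisfies $s^*s=B$ and $sB^\dagger B=s$. Consequently $p:=sB^\dagger s^*$ is a projection with $ps=s$, and $s$ is an isometry from $B$ to $p$. ∎

### 4.2 Splittings

**Definition 4.3.** We let $P(\mathbb Z^n)$ be the Grothendieck group of the isometry classes of projections on $\mathbb Z^n$.

By Lemma 4.2 every non-negative form has a class in this group. We have $P(\mathbb Z^0)=\mathbb Z$.

Assume from now on that $n\ge1$. By (2.1), projections supported on a half-space have class zero, and hence so do all bundles. Since $p\oplus(1-p)\cong1$, every element of $P(\mathbb Z^n)$ is the class of a projection. Furthermore, $[p]=0$ if and only if $p\oplus1_F\cong1_{F'}$ for some bundles $F$ and $F'$.

Let $B$ be a form on $H$, and let $p$ be a projection.

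**Definition 4.4.**

1. A *cut* of $B$ is a form $B_+$ on a bundle $H_+$ which vanishes for $x_n\ll0$, such that $\chi_tH_+=\chi_tH$ and $\chi_tB_+\chi_t=\chi_tB\chi_t$ for some $t$.
2. A *splitting* of $p$ consists of a bundle $D$ on a slab and a projection $f\le p\oplus1_D$ which vanishes for $x_n\ll0$ and coincides with $p$ for $x_n\gg0$.

If $p$ has a splitting, then $[p]=0$, because $f$ and $(p\oplus1_D)-f$ are supported on half-spaces.

**Lemma 4.5.** *If $p$ is isometric to a form which has a non-negative cut, then $p$ has a splitting.*

*Proof.* Let $B\cong p$ have the non-negative cut $B_+$. Choose a projection $p_+\cong B_+$ as in Lemma 4.2. We write $\equiv$ for equality modulo the ideal of operators whose matrix entries vanish for $x_n\gg0$.

Modulo this ideal, the identification $\chi_tH_+=\chi_tH$ is an isometry from $B_+$ to $B$. Composing it with the given isometries yields an operator $v=pvp_+$ with $v^*v\equiv p_+$ and $vv^*\equiv p$. Choose $\chi=\chi_{t'}$ with $(v^*v-p_+)\chi=0$, and consider the column
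$$w:=\big(v\chi p_+,\ (1-p_+)\chi p_+,\ (1-\chi)p_+\big).$$
Then
$$w^*w=p_+\chi p_+\chi p_++p_+\chi(1-p_+)\chi p_++p_+(1-\chi)p_+=p_+ .$$

The second component equals $(1-p_+)[\chi,p_+]$, so it takes values in a slab. The third also does, because $p_+$ vanishes for $x_n\ll0$. Let $D$ be the sum of two slab bundles containing these ranges.

Then $f:=ww^*$ is a projection below $p\oplus1_D$. It vanishes for $x_n\ll0$, and $f\equiv vv^*\equiv p$. ∎

## 5 Cuts

In this section we show that, up to stable isometry, every projection has a cut, which may be indefinite. Its negative part is the only obstruction to a splitting.

In Sections 5.1 and 5.2 all data may be required to be invariant under a subgroup $\Lambda$ of $\mathbb Z^{n-1}$. In that case $G_{n-1}$ stands for $G_{n-1}^\Lambda$.

### 5.1 The obstruction

Let $B$ be a non-negative form with a cut $B_+$. The difference $B_+-\chi_tB\chi_t$ is supported in a slab. We can write $q(B_+)=h(B_+)$ for a continuous function $h$ vanishing on $[0,\infty)$. Since $h(\chi_tB\chi_t)=0$, the projection $q(B_+)$ belongs to $\bar{\mathbf I}$.

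A projection in $\bar{\mathbf I}$ is close to, and hence equivalent to, a projection in $\bar{\mathbf A}$ supported in a slab. By collapsing, it therefore has a well-defined class in $K_0(\bar{\mathbf A}(\mathbb Z^{n-1}))$.

**Definition 5.1.** The *obstruction* $\theta(B,B_+)$ is the class of $q(B_+)$ in $G_{n-1}$.

Our cuts come from the following construction. Let $J:=1_M\oplus-1_N$, and let $z\colon N'\to M\oplus N$ satisfy $z^*Jz=-1$. Choose a bound $r$ for the propagation of $z$. The reduction $J_z=J+Jzz^*J$ then has the cut
$$(J_z)_+:=J\chi_{-r}+Jz\chi_0z^*J \tag{5.1}$$
on the bundle $\chi_{-r}(M\oplus N)$. This is the reduction of $J\chi_{-r}$ by $z\chi_0$, so it is a form.

Let $p$ be a projection satisfying (3.1).

**Lemma 5.2.** *The projection $p\oplus1_{M'}$ is isometric to a form which has a cut.*

*Proof.* Write the isometry in (3.1) as $(u,z)$, where $z$ is defined on $N'$. Then $z^*Jz=-1$ and $u^*Jz=0$, so $u^*J_zu=p\oplus1_{M'}$. There are operators $v_1,v_2$ with $uv_1+zv_2=1$. Since $J_zz=0$, we get $J_zuv_1=J_z$. Thus $u$ is an isometry to $J_z$, which has the cut (5.1). ∎

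**Lemma 5.3.** *Every element of $G_{n-1}$ is the obstruction of a cut of a non-negative form.*

*Proof.* Let $b$ be an operator on a bundle $N$ which is invertible in $\bar{\mathbf A}$ and satisfies $b^*b\ge2$. By Lemma 4.1 there is $a\colon N\to M$ with $a^*a=b^*b-1$. The column $z:=(a,b)$ satisfies $z^*Jz=-1$.

We apply Lemma 2.4.2 twice. Since $b$ is surjective, $J_z$ is non-negative. The obstruction of the cut (5.1) is the class of the cokernel of
$$b\chi_0\colon\chi_0N\to\chi_{-r}N . \tag{5.2}$$

Every element of $G_{n-1}$ is represented by a projection $\xi$ in $\bar{\mathbf A}(\mathbb Z^{n-1})$, say on the bundle $F$. Put $N:=F\otimes\ell^2(\mathbb Z)$. For the unitary $(1-\xi)\otimes1+\xi\otimes\tau$ in place of $b$, the cokernel of (5.2) is the sum of $\xi$ and a bundle on a slab.

Choose an operator $\xi'$ of finite propagation close to $\xi$, and put
$$b:=2\big((1-\xi')\otimes1+\xi'\otimes\tau\big).$$
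Then $b$ is invertible and $b^*b\ge2$. The two cokernel projections have distance less than one, so they are equivalent. ∎

### 5.2 Surgery

Let $B$ be a non-negative form with a cut $B_+$.

**Proposition 5.4.** *If $\theta(B,B_+)=0$, then $B$ has a non-negative cut.*

*Proof.* We may change $B_+$ on a slab. By assumption there are forms $S_1,S_2$ on a slab with
$$[q(B_+)]+\nu(S_1)=\nu(S_2).$$
Choose a form $S_3$ on a slab with $S_2\oplus S_3\cong1_F\oplus-1_F$. After adding $S_1\oplus S_3$ to $B_+$, the projection $q:=q(B_+)$ has the $K$-theory class of $F$. After adding $-1_{F'}$ for a further bundle $F'$ on a slab, and enlarging $F$ accordingly, $q$ is equivalent to $1_F$.

So there is $w\colon F\to H_+$ in $\bar{\mathbf A}$ with $w^*w=1_F$ and $ww^*=q$. We have $w^*B_+w\le-\epsilon$ for some $\epsilon>0$. By approximating $2\epsilon^{-1/2}w$ we find an operator $g\colon F\to H_+$ of finite propagation such that:

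1. $g^*B_+g\le-2$;
2. $qg\colon F\to\operatorname{im}q$ is invertible.

By Lemma 4.1 there is an operator $s\colon F\to F_1$, with $F_1$ supported on a slab, such that
$$s^*s=-g^*B_+g-1 .$$
Put $\tilde B:=B_+\oplus1_{F_1}$ and $y:=(g,s)$. Then $y^*\tilde By=-1$. The operator $y$ is supported in a slab, so the reduction $\tilde B_y$ is again a cut of $B$. Since $q(\tilde B)y=qg$ is onto $\operatorname{im}q$, Lemma 2.4.2 shows that $\tilde B_y$ is non-negative. ∎

**Lemma 5.5.** *If $B\oplus1_F\cong1_{F'}$ for bundles $F$ and $F'$, then $\theta(B,B_+)=0$.*

*Proof.* Replacing $(B,B_+)$ by $(B\oplus1_F,\ B_+\oplus1_{\chi_0F})$ does not change the obstruction. So we can assume that there are operators $u$ and $v$ with $u^*Bu=1$ and $Buv=B$. Then $v=u^*B$, and hence $B=Buu^*B$.

For large $t$ the operator $y:=u\chi_t$ takes values in $H_+$ and satisfies $y^*B_+y=1$. For $x_n\gg0$ the reduction $S:=(B_+)_y$ coincides with $B-Buu^*B=0$. Therefore $S$ is a form on a slab. By Lemma 2.4.1 we have $B_+\cong S\oplus1$, so $[q(B_+)]=\nu(S)$. ∎

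### 5.3 The classification of projections

We now take $\Lambda$ to be trivial.

**Corollary 5.6.** *We have $[B]=0$ in $P(\mathbb Z^n)$ if and only if $\theta(B,B_+)=0$.*

*Proof.* One implication is Lemma 5.5. The other follows from Proposition 5.4 and Lemma 4.5. ∎

Let $n\ge1$.

**Theorem 5.7.** *The obstruction induces an isomorphism $\theta\colon P(\mathbb Z^n)\to G_{n-1}$. Hence*
$$
P(\mathbb Z^n)\cong
\begin{cases}
\mathbb Z/2^{k-1}& n=2k+1,\ k\ge1,\\
0&\text{otherwise.}
\end{cases}
$$
*Every class is represented by a $\mathbb Z^n$-invariant projection.*

*Proof.* Consider the pairs $(B,B_+)$ consisting of a non-negative form and a cut. They are closed under direct sums, and the two maps
$$(B,B_+)\mapsto[B],\qquad (B,B_+)\mapsto\theta(B,B_+)$$
are additive. The first is onto $P(\mathbb Z^n)$ by Corollary 3.5.3 and Lemma 5.2. The second is onto $G_{n-1}$ by Lemma 5.3.

Suppose that two pairs have the same image under one of the maps. Choose a third pair whose image is the negative of this element. Its sums with the two given pairs lie in the kernel of that map, and hence in the kernel of the other one by Corollary 5.6. So the two pairs also have the same image under the other map. This gives the isomorphism, and Corollary 3.5.1 computes the group.

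Every element of $G_{n-1}$ is represented by a $\mathbb Z^{n-1}$-invariant projection $\xi$. For such $\xi$, the constructions in Lemmas 5.3 and 4.2 can be carried out $\mathbb Z^n$-invariantly. ∎

**Corollary 5.8.** *For every odd $n\ge5$ there is a translation-invariant projection of finite propagation on $\mathbb Z^n$ whose range has no orthonormal basis of vectors with supports of uniformly bounded diameter.*

*Proof.* Given such a basis, place each vector at a point of its support. This defines a bundle $F$ with $p\cong1_F$, so $[p]=0$. Now take $p$ with $[p]\ne0$. ∎

**Example 5.9.** Let $n=2k+1$, and let $\gamma_1,\dots,\gamma_n$ be anticommuting Hermitian involutions of $\mathbb C^{2^k}$. Let $b$ be a large multiple of the nearest-neighbour operator with symbol
$$\sum_j\gamma_j\sin\phi_j+i\Big(n-1-\sum_j\cos\phi_j\Big).$$
This symbol is the pull-back of a generator of $K^1(S^n)$ along a map of degree $\pm1$. Its Toeplitz index is thus $\pm\beta_{[n-1]}$. So the form $J_z$ constructed from $b$ in the proof of Lemma 5.3 generates $P(\mathbb Z^n)$.

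# Part III. Quantum walks

## 6 The classification of walks

### 6.1 Walks and circuits

**Definition 6.1.** A *quantum walk* is a unitary automorphism of a bundle in $\mathbf A(\mathbb Z^d)$. It is a *coin* if it is block diagonal for a partition of $\mathbb Z^d$ into sets of uniformly bounded diameter. A *circuit* is a finite product of coins.

The conjugate of a coin by a unitary of finite propagation is a circuit. Indeed, we can sort the blocks into finitely many classes such that blocks in the same class are far apart. The conjugate of the part belonging to one class is then a coin.

We regard all bundles as subbundles of the constant family $\bigcup_j\mathbb C^j$, and we extend walks by the identity. The walks then form a group in which the circuits are a normal subgroup. The quotient is $QW(\mathbb Z^d)$. Thus $[U]=0$ if and only if $U\oplus1_F$ is a circuit for some bundle $F$.

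The flip of $H\oplus H$ is a coin. It follows that $QW(\mathbb Z^d)$ is abelian, with addition given by the direct sum. Walks which are conjugate by a unitary $V\colon H\to H'$ have the same class, since $V$ and $V^*$ combine to a walk on $H\oplus H'$. By (2.1), a walk which is the identity outside a half-space has class zero.

### 6.2 The index

Let $f$ and $f'$ be projections which coincide with $\chi_0$ outside a slab. For large $t$ we put
$$[f,f']:=[f-\chi_t]-[f'-\chi_t]\in P(\mathbb Z^{d-1}).$$
This class is independent of $t$ and satisfies $[f,f']+[f',f'']=[f,f'']$.

It is also invariant under conjugation by a walk $U$. Indeed, for $t'\gg t$ the projection $UfU^*-\chi_{t'}$ is the orthogonal sum of $U(f-\chi_t)U^*$ and a projection which does not depend on $f$. Therefore
$$\operatorname{ind}(U):=[U\chi_0U^*,\chi_0]$$
is additive under composition. It vanishes on a coin, because only the blocks near the hyperplane $x_d=0$ affect $\chi_0$.

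Let $d\ge1$.

**Proposition 6.2.** *The index is an isomorphism $QW(\mathbb Z^d)\to P(\mathbb Z^{d-1})$.*

*Proof.* For a projection $p$ on $\mathbb Z^{d-1}$, the walk
$$U_p:=(1-p)\otimes1+p\otimes\tau^{-1}$$
has index $[p]$. This proves surjectivity.

Assume that $\operatorname{ind}(U)=0$. For large $t$ put $e:=U\chi_0U^*-\chi_t$ and $e':=\chi_0-\chi_t$. After adding an ancilla at height $0$, there is an operator $w$ on the bundle over a slab with $w^*w=e$ and $ww^*=e'$. We add a second copy of this slab bundle at height $-1$ and consider the unitary
$$V:=\begin{pmatrix}w&1-e'\\1-e&w^*\end{pmatrix},\tag{6.1}$$
extended by the identity. It conjugates $e\oplus0$ to $e'\oplus0$. Hence $VU$ commutes with $\chi_0$.

So $U=V^*(VU)$ is a product of three walks, each of which is the identity outside a half-space. We conclude that $[U]=0$. ∎

**Theorem 6.3.** *The group $QW(\mathbb Z^d)$ is infinite cyclic for $d=1$, cyclic of order $2^{d/2-2}$ for even $d\ge6$, and trivial for all other $d\ge1$. Every class has a translation-invariant representative.*

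*Proof.* Combine Proposition 6.2 with Theorem 5.7 and $P(\mathbb Z^0)=\mathbb Z$. If $p$ is translation invariant, then so are $U_p$ and its inverse. ∎

## 7 The periodic case

The ancillas produced by (2.1) have unbounded dimension. In this section we show that periodic data only require periodic ancillas.

We call a bundle or an operator *periodic* if it is equivariant for some subgroup of finite index. This subgroup may shrink during a construction.

A *shift* is a walk on a sum $H'\oplus H''$ of $\Lambda$-equivariant bundles which acts by an element of $\Lambda$ on $H'$ and by the identity on $H''$. Its index is a difference of classes of bundles. For $d\ge2$ a shift therefore has class zero.

**Definition 7.1.** A periodic projection $p$ is *elementary* if $p\oplus1_F\cong1_{F'}$ for periodic bundles and a periodic isometry. A periodic walk is *elementary* if, after adding a periodic ancilla, it is a product of shifts and periodic coins.

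Let $p$ be a periodic projection on $\mathbb Z^n$.

**Theorem 7.2.** *The projection $p$ is elementary if and only if $n=0$ or $[p]=0$ in $P(\mathbb Z^n)$.*

*Proof.* Necessity and the case $n=0$ are clear. We argue by induction on $n$. The groups $P(\mathbb Z^m)$ are finite for $m\ge1$. So the induction hypothesis implies that every periodic projection on $\mathbb Z^{n-1}$ has an elementary multiple.

Assume that $[p]=0$. By the equivariant part of Corollary 3.5.3 and Lemma 5.2, we can add a periodic bundle to $p$ and then assume that it is periodically isometric to a form $B$ with a cut $B_+$. This cut is invariant under some $\Lambda=\ell\mathbb Z^{n-1}$. Write
$$[q(B_+)]=\sum_Ia_I\beta_I\quad\text{in }K^0(\hat\Lambda).$$

If $n-1=2k\ge2$, then $a_{[n-1]}$ is divisible by $2^{k-1}$, by Proposition 3.3.3 and Corollary 5.6. Restriction from $\Lambda$ to $2^n\Lambda$ is the transfer for a covering of tori, and it multiplies $a_I$ by $2^{n(n-1-|I|)}$. By Corollary 3.5.2, the obstruction vanishes in the equivariant group after this restriction. Proposition 5.4 and Lemma 4.5 thus give a splitting $f\le p\oplus1_D$ which is periodic in the first $n-1$ directions.

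Let $T$ be a large multiple of the period of $p$. Let $f_j$ and $D_j$ be the translates of $f$ and $D$ by $\tau^{jT}$. We put
$$\tilde p:=p\oplus\bigoplus_j1_{D_j},\qquad g_j:=f_j+\sum_{i>j}1_{D_i}\le\tilde p .$$
There is a constant $c$, independent of $T$, such that $g_j$ is supported in $\{x_n\ge jT-c\}$ and $\tilde p-g_j$ is supported in $\{x_n\le jT+c\}$. For $T>2c$ it follows that $g_{j+1}\le g_j$.

Hence $\tilde p$ is the orthogonal sum of the translates of the projection $e:=g_0-g_1$, which is supported in a slab. After collapsing, some multiple $e^{\oplus\mu}$ is elementary. Grouping $\mu$ consecutive translates, we see that $\tilde p$ is periodically isometric to a sum of translates of $e^{\oplus\mu}$ with spacing $\mu T$. So $\tilde p$ is elementary, and therefore $p$ is elementary. ∎

Let $U$ be a periodic walk on $\mathbb Z^d$.

**Theorem 7.3.** *The walk $U$ is elementary if and only if $d\le1$ or $[U]=0$ in $QW(\mathbb Z^d)$.*

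*Proof.* Necessity and the case $d=0$ are clear. We argue by induction on $d$. By Theorem 6.3 and the induction hypothesis, every periodic walk on $\mathbb Z^{d-1}$ has an elementary multiple with respect to direct sums.

Consider first a periodic walk which is block diagonal for a periodic partition of $\mathbb Z^d$ into slabs. Grouping sufficiently many consecutive slabs, we can assume that the collapsed block is elementary. Its coins are coins on $\mathbb Z^d$. Its shifts become shifts on $\mathbb Z^d$ after conjugation by a coin whose blocks are the vertical columns of the slabs. So such a walk is elementary.

Now let $U$ satisfy the condition in the theorem. By Theorem 7.2 the projection $U\chi_0U^*-\chi_t$ is elementary after collapsing. Thus the index of $U$, formed in the Grothendieck group of periodic projections, is a difference of two classes of periodic bundles. We cancel it by adding two shifts in the last direction on periodic ancillas.

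The unitary $V$ in (6.1) can then be chosen periodic in the first $d-1$ directions. We repeat $V$ and its ancillas at all heights $jT$, for a large multiple $T$ of the period of $U$. This gives a periodic walk $\tilde V$ such that $\tilde VU$ commutes with every $\chi_{jT}$.

Both $\tilde V$ and $\tilde VU$ are block diagonal for periodic partitions into slabs. They are therefore elementary, and so is $U$. ∎

**Corollary 7.4.** *If $d\le5$ or $d$ is odd, then every periodic quantum walk on $\mathbb Z^d$ is elementary. If $d\ge6$ is even, then the $2^{d/2-2}$-th power of every periodic walk is elementary, and no smaller positive exponent has this property.*

*Proof.* Combine Theorems 6.3 and 7.3. ∎
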